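# Trapped surface formation in ultrarelativistic collisions for the Einstein–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two arbitrarily weak pulses of electromagnetic or gravitational radiation, with arbitrary profiles, form an outer trapped surface when they collide at a suitable large boost. The initial data are smooth and asymptotically flat on $\mathbb R^3$, contain no trapped or marginally trapped surface, and place the pulses arbitrarily many Schwarzschild radii apart. If each pulse has energy $\mu$, the result covers every impact parameter below $2.4\mu$. In a head-on collision the surface encloses a disc of any radius below $4\mu$. This establishes, for smooth solutions, the picture that Penrose and Eardley–Giddings derived for idealized shock waves. The result includes the vacuum equations, and the proof needs neither a short-pulse ansatz nor a large-data energy estimate.

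## 1 Introduction

### 1.1 Background

We consider a $(3+1)$-dimensional spacetime $(\mathcal M,g)$ and a two-form $F$ satisfying

$$R_{\mu\nu}=F_{\mu\lambda}F_\nu{}^\lambda-\tfrac14 g_{\mu\nu}F_{\lambda\tau}F^{\lambda\tau},\qquad dF=0,\qquad d{*F}=0. \tag{1.1}$$

A *slice* is a smooth spacelike Cauchy hypersurface. If $\Omega$ is a compact domain with smooth boundary in a slice, we write $\theta$ for the expansion of the outgoing future null normal of $\partial\Omega$. The surface $\partial\Omega$ is *outer trapped* if $\theta<0$ everywhere. The importance of such surfaces comes from the following standard form of Penrose's theorem [22].

**Theorem 1.1.** *A globally hyperbolic solution of (1.1) with non-compact slices that contains an outer trapped surface is future null geodesically incomplete.*

#### 1.1.1 The Einstein vacuum case

Christodoulou [11] showed that trapped surfaces can form in evolution. His data are *short pulses*, which obey a hierarchy of upper bounds that has to be propagated by energy estimates. The hierarchy was relaxed by Klainerman–Rodnianski [17] and made scale-critical by An–Luk [4] and An [2]. Klainerman–Luk–Rodnianski [16] showed that focusing along a small open set of generators can suffice.

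Asymptotically flat Cauchy data that form trapped surfaces were constructed by Li–Yu [20] and, by characteristic gluing, by Kehle–Unger [15]. For recent developments see [8, 9, 24].

#### 1.1.2 The Einstein–Maxwell case

Yu [25] extended the short-pulse method to (1.1). An–Athanasiou [3], the starting point of the present paper, proved a scale-critical criterion from past null infinity. They require a lower bound on $\int(|\hat\chi|^2+|\alpha_F|^2)$ in every direction, and upper bounds on fifteen angular derivatives of the data. The radiation is therefore spread over a sphere and aimed at its centre.

#### 1.1.3 High-energy collisions

A different mechanism has been expected since 1974: two localized objects should form a black hole when they collide with enough energy, whatever they are made of. Penrose found a marginally trapped surface in the head-on collision of two Aichelburg–Sexl shocks [1]; his unpublished argument is described in [13]. Eardley–Giddings [13] extended it to non-zero impact parameter. Sources of finite size were discussed in [14, 18] and almost-plane waves in [26]. Numerical evidence is given in [10, 23].

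The shock metrics are distributional, have singular point sources and are not asymptotically flat. To my knowledge, the prediction has not been proved for smooth solutions arising from regular data. The existence theorems above do not give it, because the energy is concentrated in a region arbitrarily small compared with the expected trapped surface.

### 1.2 Main Results

Let $(T,X,Z)\in\mathbb R\times\mathbb R^2\times\mathbb R$ be inertial coordinates, and put $U=T-Z$, $V=T+Z$. A *pulse* is a smooth, compactly supported solution $(\dot g,\dot k,\dot E,\dot B)$, on $T=0$, of the constraint equations linearized at Minkowski space. We translate it so that its support lies in the cone

$$\mathcal C=\{Z\le -1-|X|\}.$$

Let $\dot W$ and $\dot F$ be the curvature and the Maxwell field of its linear evolution. On the null plane $V=4$ set

$$\sigma_{AB}=-\int_0^U\dot W_{AUBU}\,dU',\qquad \alpha_A=\dot F_{AU},\qquad \mathcal E=\int_{\mathbb R^2}\int_0^\infty\big(|\sigma|^2+|\alpha|^2\big)\,dU\,dX. \tag{1.2}$$

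We assume $0<\mathcal E<\infty$. This only excludes trivial pulses, since $\mathcal E/8\pi$ is the null component $-P\cdot\partial_U$ of the conserved energy–momentum of the linear wave.

Take two pulses, with fluxes $\mathcal E_1$ and $\mathcal E_2$. Give them amplitude $\varepsilon$ and boost them towards each other with Doppler factor $\lambda$, that is, with Lorentz factor $(\lambda+\lambda^{-1})/2$. To leading order, their centre-of-mass energy is $2\mu$, where

$$\mu=\frac{\lambda\varepsilon^2}{8\pi}\sqrt{\mathcal E_1\mathcal E_2}. \tag{1.3}$$

We state three theorems. The first provides the initial data. Laboratory coordinates are denoted by $(t,x,z)$, with $x\in\mathbb R^2$.

**Theorem 1.2.** *Given two pulses and points $y_1,y_2\in\mathbb R^2$, there is $\varepsilon_0>0$ such that the following holds. Let*

$$0<\varepsilon\le\varepsilon_0,\qquad \varepsilon^{-2}\le\lambda\le\exp(\varepsilon^{-1/4}). \tag{1.4}$$

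*For every sufficiently large $R$ there are smooth, asymptotically flat data for (1.1) on $\Sigma\cong\mathbb R^3$ with the following properties.*

1. *In the ball of radius $R$ the data are Minkowskian outside two disjoint cones. In the $i$-th cone, and in its rest frame, they differ from flat data by $\varepsilon$ times the $i$-th pulse, up to $O(\varepsilon^2)$.*
2. *The two rest frames approach each other along the lines $x=\mu y_i$, with Doppler factor $\lambda$. The pulses start at laboratory distance at least $5\lambda$.*
3. *There is no compact domain in $\Sigma$ whose boundary has $\theta\le0$.*

*If the pulses have no Maxwell part, the data are vacuum data.*

Let $\mathcal D\subset\mathbb R^2$ be a bounded, connected domain with smooth boundary that contains $y_1$ and $y_2$. Let $G(y,y')\sim-\log|y-y'|$ be its Dirichlet Green's function, and put $G_i=G(\cdot,y_i)$. We call $\mathcal D$ *admissible* if

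$$16\,|\nabla G_1|\,|\nabla G_2|>1\quad\text{on }\partial\mathcal D. \tag{1.5}$$

This is the strict form of the matching condition in [13]. The second theorem is the main result.

**Theorem 1.3.** *Suppose that $\mathcal D$ is admissible. There is $\mu_0$, depending only on the pulses, on $y_1,y_2$ and on $\mathcal D$, such that the following holds after decreasing $\varepsilon_0$. If $\mu\ge\mu_0$ and $R$ is large, then the maximal development of the data of Theorem 1.2 contains an outer trapped surface.*

*More precisely, every sufficiently late slice contains a compact domain with outer trapped boundary. This domain contains the intersection of the slice with the causal future of the flat region $\{t=z=0,\ x\in\mu\mathcal D\}$.*

The third theorem makes the condition explicit.

**Theorem 1.4.** *An admissible domain exists whenever the impact parameter $b=\mu|y_1-y_2|$ is smaller than $\frac{12}{5}\mu$. If $b=0$, then $\mu\mathcal D$ can be taken to be the disc of any radius smaller than $4\mu$.*

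The number $4\mu$ is the Schwarzschild radius of the total energy, and it is the radius found by Penrose. Eardley–Giddings obtained domains with equality in (1.5) up to $b\approx3.219\mu$. Shrinking such a configuration by any factor makes the inequality strict.

The condition $\mu\ge\mu_0$ says that the Schwarzschild radius exceeds the size of the pulses by a fixed factor. The initial separation is of order $\varepsilon^{-2}\mu$. Every large boost is covered, with amplitudes $C\lambda^{-1/2}\le\varepsilon\le(\log\lambda)^{-4}$.

The theorems have limits. We do not control the ingoing expansion of the surface. Each pulse carries a Coulomb tail confined to a cone. The data are posed on a Cauchy hypersurface and not at past null infinity. We prove nothing about cosmic censorship or the final state.

### 1.3 New Ingredients

1. **Lorentz invariance replaces the large-data existence theorem.** In its own frame each pulse is a small solution, and it is needed only on a fixed compact set. The large parameter appears only in the relation between the two frames.

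2. **The pulses are superposed exactly.** Following Carlotto–Schoen [7] and Mao–Tao [21], we confine the gravitational field of each pulse to a cone behind it. The two solutions are then separated by a flat region until their fronts meet.

3. **No estimate is needed in the interaction region or on the gravitational shocks.** We place a version of the Penrose–Eardley–Giddings surface in the flat region *ahead* of the fronts. Its outgoing expansion is negative except on two small patches, whose generators cross the pulses and are refocused. Raychaudhuri's equation controls all other generators. The use of a Green's function to concentrate the positive expansion is related to [16].

4. **A geometric criterion turns reconvergence of generators into a smooth outer trapped surface.** It uses only the null energy condition and a smoothing of corners as in Kriele–Hayward [19].

## 2 Setting, equations and notations

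### 2.1 Null expansions

Let $L$ be an affinely parametrized generator of a null hypersurface, with null second fundamental form $\chi$ and expansion $\theta=\operatorname{tr}\chi$. In a parallel frame,

$$\chi'=-\chi^2-R(\cdot,L,\cdot,L),\qquad \theta'=-\tfrac12\theta^2-|\hat\chi|^2-|F(\cdot,L)|^2. \tag{2.1}$$

In particular, a negative expansion stays negative.

On a slice with data $(g,k)$, let $\Phi$ be a function with $d\Phi\ne0$. Its level sets, oriented by $\nabla\Phi$, have expansion

$$\theta[\Phi]=|\nabla\Phi|^{-1}\operatorname{tr}_\Pi\nabla^2\Phi+\operatorname{tr}_\Pi k,\qquad \Pi=\ker d\Phi. \tag{2.2}$$

If $\Phi$ attains its maximum over a compact domain $\Omega$ at $q$, then $q\in\partial\Omega$ and $\theta(\partial\Omega)\ge\theta[\Phi]$ at $q$. If moreover $\theta(\partial\Omega)\le0\le\theta[\Phi]$ near $q$, the strong maximum principle shows that $\partial\Omega$ and the level set coincide near $q$ (see [5]).

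### 2.2 The coordinate systems

Put $u=t-z$ and $v=t+z$, so that the Minkowski metric is $\mathbf m=-du\,dv+|dx|^2$. Write $y=(x,z)$ and $x_i=\mu y_i$. The two rest frames are

$$(U_1,V_1,X_1)=(\lambda u,\ 4+v/\lambda,\ x-x_1),\qquad (U_2,V_2,X_2)=(\lambda v,\ 4+u/\lambda,\ x-x_2). \tag{2.3}$$

Both changes of coordinates are isometries of $\mathbf m$. In a rest frame we write $d=|(X,Z)|$.

A graph $\{u=0,\ v=-\Psi(x)\}$ has the two future null normals $\partial_v$ and

$$L=\partial_u-\tfrac12\nabla\Psi\cdot\partial_x+\tfrac14|\nabla\Psi|^2\partial_v,\qquad\text{with}\quad \chi=-\tfrac12\nabla^2\Psi,\quad \theta=-\tfrac12\Delta\Psi. \tag{2.4}$$

The same formulae hold in each rest frame.

Unless stated otherwise, constants do not depend on $\varepsilon$, $\lambda$ or $R$.

## 3 The preliminary estimates

Throughout this section we consider a single pulse in its rest frame.

### 3.1 Localized initial data

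**Proposition 3.1.** *For small $\varepsilon$ there are smooth data $(g,k,E,B)$ for (1.1) on $\mathbb R^3$ that equal $(e,0,0,0)$ outside $\mathcal C$. The fields $E$ and $B$ are supported in the support of the pulse. Moreover,*

$$|\partial^j(g-e)|\le C\varepsilon\, d^{-1-j},\qquad |\partial^jk|\le C\varepsilon\, d^{-2-j},\qquad j\le10, \tag{3.1}$$

*and $(g-e,k,E,B)=\varepsilon(\dot g,\dot k,\dot E,\dot B)+O(\varepsilon^2)$ in $C^{10}$.*

*Proof.* We use the conic solution operators of [21]. Set $\sqrt{\det g}\,(E,B)=\varepsilon(\dot E,\dot B)$, which solves the Maxwell constraints for every $g$. Introduce the unknowns

$$h=g-e-\operatorname{tr}_e(g-e)\,e,\qquad \pi=k-(\operatorname{tr}_ek)\,e.$$

The Einstein constraints take the form

$$\partial_i\partial_jh^{ij}=\mathcal N_0,\qquad \partial_i\pi^{ij}=\mathcal N^j.$$

Here $\mathcal N_0$ is a sum of terms $h\,\partial^2h$, $\partial h\,\partial h$, $\pi\pi$, and $\mathcal N^j$ is a sum of terms $h\,\partial\pi$, $\partial h\,\pi$. The coefficients are smooth functions of $h$. Each equation also has a compactly supported source of size $\varepsilon^2$.

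Choose $\kappa\in C^\infty(S^2)$ with integral one, supported in the directions $Z<-|X|$. For $\xi\in\mathbb R^3$ put

$$K^{ij}(\xi)=\kappa\Big(\frac{\xi}{|\xi|}\Big)\frac{\xi^i\xi^j}{|\xi|^3},\qquad \tilde K^{ij}_l=\delta^j_l\,\partial_mK^{im}+\delta^i_l\,\partial_mK^{jm}-\partial_lK^{ij}.$$

Integration along rays gives $\partial_i\partial_jK^{ij}=\delta_0$, and hence $\partial_i\tilde K^{ij}_l=\delta^j_l\delta_0$. Convolution with either kernel preserves support in $\mathcal C$.

The kernels are smooth away from the origin and homogeneous of degrees $-1$ and $-2$. The weighted Schauder estimates for the Newtonian potential therefore apply to them. They give bounded maps

$$K*:C^{10,1/2}_{-4}\to C^{12,1/2}_{-1},\qquad \tilde K*:C^{10,1/2}_{-4}\to C^{11,1/2}_{-2},$$

where the lower index is the decay rate. The nonlinearities map $C^{12,1/2}_{-1}\times C^{11,1/2}_{-2}$ smoothly into $C^{10,1/2}_{-4}$ near zero, and they are quadratically small. Hence

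$$(h,\pi)=\varepsilon(\dot h,\dot\pi)+(K*\mathcal N_0,\ \tilde K*\mathcal N)$$

has a solution of size $O(\varepsilon)$, supported in $\mathcal C$, by the contraction principle.

For smoothness, take difference quotients in this equation. They commute with convolution, and the linearization of the right-hand side has norm $O(\varepsilon)$ on the same space. Thus each derivative of $(h,\pi)$ lies in that space, by induction on its order. ∎

### 3.2 The evolution of one pulse

We evolve these data in wave coordinates, with unit lapse and zero shift on $T=0$. We use three standard facts.

**(a) Finite speed of propagation.** The solution equals $(\mathbf m,0)$ at all points whose spatial distance from $\mathcal C$ exceeds $|T|$. In particular, this holds in the wedge $\{U<1,\ V>-1\}$.

**(b) Smooth dependence on the data.** Given a compact set of Minkowski space, the solution exists there for small $\varepsilon$. It differs from $(\mathbf m,0)$ by $\varepsilon$ times the linear evolution of the pulse, up to $O(\varepsilon^2)$ in $C^4$.

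**(c) The boost theorem** of Christodoulou–O'Murchadha [12]. The data are vacuum outside a ball and satisfy (3.1). Hence, for all $\vartheta<1$ and $p<1$, there is $d_0$ such that the development contains the region $\{|T|\le\vartheta(d-d_0)\}$. There the metric satisfies $\partial^j(g-\mathbf m)=O(d^{-p-j})$ for $j\le3$.

### 3.3 The focusing estimate

For $U_0>0$ define

$$e_{U_0}(X)=\int_0^{U_0}\big(|\sigma|^2+|\alpha|^2\big)(U,X)\,dU.$$

**Proposition 3.2.** *Fix $U_0$, $r_0$ and $C_0$. Let $\psi$ be smooth on $\{|X|\le r_0+1\}$, with*

$$1\le\psi\le\varepsilon^{-1},\qquad |\nabla\psi|+|\nabla^2\psi|\le C_0.$$

*Consider the null geodesics that leave the surface $\{U=0,\ V=4-\varepsilon^2\psi(X)\}$ in the direction (2.4). For small $\varepsilon$ they exist, without focal points, up to affine parameter $U_0$. At that parameter,*

$$\theta\le\varepsilon^2\Big(-\tfrac12\Delta\psi(X)-e_{U_0}(X)\Big)+C\varepsilon^3,\qquad |X|\le r_0. \tag{3.2}$$

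*These geodesic segments lie in the future Cauchy development of $\{T=0,\ Z<4,\ d<d_1\}$, where $d_1$ does not depend on $\varepsilon$.*

*Proof.* By (b), each geodesic stays within $O(\varepsilon)$ of the line $\{V=4,\ X=\text{const}\}$. Along it,

$$R(e_A,L,e_B,L)=\varepsilon\dot W_{AUBU}+O(\varepsilon^2),\qquad F(e_A,L)=\varepsilon\alpha_A+O(\varepsilon^2).$$

Initially $\chi=-\frac12\varepsilon^2\nabla^2\psi$. The first equation in (2.1) gives $\chi=\varepsilon\sigma+O(\varepsilon^2)$, so there are no focal points. The tensor $\sigma$ is trace-free. Integrating the second equation in (2.1) gives (3.2).

For the last claim, work in a fixed large region $\{0\le T\le T_*-d/2\}$. Solve the eikonal equation there, with $\tilde V=Z$ on $T=0$ and $\partial_T\tilde V>0$. Then $\tilde V=V+O(\varepsilon)$ in $C^2$, and $\tilde V=V$ where $U<1$. The function $\tilde V$ is non-decreasing along future causal curves, so it suffices to show that $\tilde V<4$ on our segments.

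The field $L'=-\frac12D\tilde V$ is null and geodesic, and $L-L'=O(\varepsilon^2)$ initially. Since $D_L(L-L')=-D_{L-L'}L'$, this bound persists. Both vectors are null, so

$$L\tilde V=-2g(L,L')=g(L-L',L-L')=O(\varepsilon^4).$$

Thus $\tilde V\le4-\varepsilon^2+C\varepsilon^4<4$. ∎

## 4 The initial data

In this section we prove Theorem 1.2.

### 4.1 Superposition of the two pulses

Let $\beta=(\lambda^2-1)/(\lambda^2+1)$. The hyperplanes $T_1=0$ and $T_2=0$ are

$$t=\pm\beta z-\frac4{\lambda+\lambda^{-1}}.$$

On the first of them, $u=-Z_1/\lambda$ and $v=\lambda(Z_1-4)$. In particular, $t<-\frac32\lambda$ at $Z_1=1$.

Choose a smooth, even, concave function $\tau(z)\le-\lambda$ that equals $-\lambda$ near $z=0$ and whose graph contains the half-spaces $\{T_i=0,\ Z_i\le1\}$. On $\Sigma^0=\{t=\tau(z)\}$ prescribe the data of Proposition 3.1 on the two half-spaces, and the data induced by $\mathbf m$ between them. These data are smooth and satisfy the constraints, because they are Minkowskian wherever two prescriptions meet. The cones lie in $|z|\ge\frac52\lambda$.

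By finite speed of propagation, the development of $\Sigma^0$ contains the flat region

$$\mathcal F=\{u<1/\lambda,\ v<1/\lambda,\ t\ge\tau(z)\}. \tag{4.1}$$

The sets $\{T_i=0,\ Z_i<4\}$ lie in $\Sigma^0\cup\mathcal F$. They are acausal and carry the data of a single pulse. By uniqueness, their future Cauchy developments also embed in the development of $\Sigma^0$.

### 4.2 The asymptotically flat end

We now bend $\Sigma^0$ at large distances. In this subsection $\varepsilon$ and $\lambda$ are fixed, and constants may depend on them.

Consider the region $\{\tau(z)\le t\le0\}$ for large $|y|$. It is uniformly spacelike to the origin, so (c) applies to it in both rest frames. Use the first one-pulse solution for $z\le0$ and the second for $z\ge0$. By (a), both are Minkowskian on $\{|z|\le c|y|\}$ for a small $c>0$. We obtain one smooth solution on this region, with

$$\partial^j(g-\mathbf m)=O(|y|^{-p-j}),\qquad j\le3,\quad \tfrac12<p<1. \tag{4.2}$$

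Let $\zeta$ be a cutoff with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define

$$\Sigma=\{t=\tau_R(y)\},\qquad \tau_R=\zeta\Big(\frac{\log|y|}{\log R}\Big)\tau(z).$$

We have $|\nabla\tau_R|\le\beta+O(1/\log R)$, so $\Sigma$ is spacelike for large $R$. It coincides with $\Sigma^0$ for $|y|\le R$ and with $\{t=0\}$ for $|y|\ge R^2$. By (4.2), the induced data are asymptotically flat. They have properties 1 and 2 of Theorem 1.2.

Any given compact subset of the development of $\Sigma^0$ lies in the development of $\Sigma$ once $R$ is large.

### 4.3 Absence of trapped surfaces

Suppose that $\Omega\subset\Sigma$ is a compact domain with $\theta\le0$ on its boundary.

**Step 1: $\Omega\subset\{|y|\le\lambda^3\}$.** Let $\Phi_0=|y|-t$. Its level sets on $\Sigma$ are sections of Minkowskian future light cones. We claim that $\theta[\Phi_0]>0$ wherever $\Phi_0>\lambda^3$. This is immediate where the solution is Minkowskian.

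Consider a point of one of the cones with $|y|\le R$ and $\Phi_0=s>\lambda^3$. In the rest frame the level set is a round sphere, of some radius $r\le\lambda s$. By (2.3), the point satisfies $d\ge s/(C\lambda)$. Hence (3.1) gives

$$\theta[\Phi_0]\ge\frac1r-\frac{C\varepsilon}{d^2}\ge\frac1{\lambda s}-\frac{C\varepsilon\lambda^2}{s^2}>0.$$

At the remaining points we have $|y|\ge R$ and $|z|\ge c|y|$. There the slice is uniformly spacelike and $|\nabla^2\tau_R|\le C/|y|$, with constants that depend on $\lambda$ but not on $R$. The Minkowskian expansion is at least $c'/|y|$, and (4.2) changes it by $O(|y|^{-1-p})$. This proves the claim for large $R$.

Considering the maximum of $\Phi_0$ on $\Omega$, we conclude that $\Phi_0\le\lambda^3$ there. Since $t\le0$ on $\Sigma$, Step 1 follows.

**Step 2: a barrier for $|x|<2\lambda^3$.** Let $\ell$ be Minkowskian arclength along the curve $t=\tau(z)$, increasing with $z$. In the coordinates $(\ell,x)$ the Minkowskian data have Euclidean metric, and their second fundamental form is a multiple of $d\ell^2$. It vanishes on the two half-spaces.

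Put $\Lambda(X)=\log(3+|X|^2)$ and $\delta=\varepsilon^{3/4}$. Choose a cutoff $\phi$ with values in $[0,1]$, equal to $1$ for $Z\le-1$ and to $0$ for $Z\ge0$. Define

$$\Phi=\ell+\delta\,\phi(Z_i)\,\Lambda(X_i)^2\quad\text{on the $i$-th half-space},\qquad \Phi=\ell\quad\text{elsewhere}.$$

With $\langle X\rangle^2=3+|X|^2$, a direct computation gives

$$\Delta\Lambda^2\ge8\langle X\rangle^{-2},\qquad |\nabla\Lambda^2|\le C\Lambda\langle X\rangle^{-1},\qquad |\nabla^2\Lambda^2|\le C\Lambda\langle X\rangle^{-2}.$$

For $|x|<2\lambda^3$, condition (1.4) gives $\delta\Lambda^2\le C\varepsilon^{1/4}$. Thus $\partial_\ell\Phi=1+O(\varepsilon^{1/4})$, and each level set is a graph over this disc.

Where $\phi=0$, and between the half-spaces, the level sets are planes and $\theta[\Phi]=0$. Elsewhere their normal makes an angle $O(\delta\phi\Lambda/\langle X\rangle)$ with $\partial_\ell$. For the Euclidean metric we therefore have

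$$\operatorname{tr}_\Pi\nabla^2\Phi=\delta\phi\Big(\Delta\Lambda^2+O\big(\delta\Lambda^2\langle X\rangle^{-2}\big)\Big)\ge4\delta\phi\,\langle X\rangle^{-2}.$$

In the cones $\phi=1$, and by (3.1) the true data change $\theta[\Phi]$ by at most $C\varepsilon\langle X\rangle^{-2}$. Since $\varepsilon\ll\delta$, we obtain $\theta[\Phi]\ge0$ throughout $\{|x|<2\lambda^3\}$.

Apply the strong maximum principle at a maximum point of $\Phi$ on $\Omega$. It shows that $\partial\Omega$ contains a whole graph over $\{|x|<2\lambda^3\}$. This contradicts Step 1 and proves Theorem 1.2. ∎

## 5 A criterion for trapped surfaces

In this section $(\mathcal M,g)$ is any smooth globally hyperbolic spacetime with connected, non-compact slices that satisfies the null energy condition.

### 5.1 Smoothing of corners

The first lemma is a localized version of a lemma of Kriele–Hayward [19]. We include the proof.

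**Lemma 5.1.** *Let $D_1,D_2$ be compact smooth domains in a slice, with transversal boundaries. Let $O,O'$ be open sets with $\overline O\subset O'$. If $\theta<0$ on $\partial D_i\setminus O$ for $i=1,2$, then there is a compact smooth domain $D\supset D_1\cup D_2$ with $\theta<0$ on $\partial D\setminus O'$.*

*Proof.* Write $D_i=\{f_i\le0\}$, where $f_i$ is a proper defining function. Choose a smooth even function $\rho$ with $\rho(s)=|s|$ for $|s|\ge1$ and $\rho''>0$ on $(-1,1)$. For small $\delta>0$ set

$$f=\frac{f_1+f_2}2-\delta\,\rho\Big(\frac{f_1-f_2}{2\delta}\Big)\le\min(f_1,f_2),\qquad D=\{f\le0\}.$$

Outside an $O(\delta)$-neighbourhood of $\partial D_1\cap\partial D_2$, the boundary of $D$ lies in $\partial D_1\cup\partial D_2$. Inside it, with $a=(1-\rho')/2\in[0,1]$,

$$df=a\,df_1+(1-a)\,df_2,\qquad \nabla^2f=a\nabla^2f_1+(1-a)\nabla^2f_2-\frac{\rho''}{4\delta}(df_1-df_2)^{\otimes2}.$$

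By transversality, $df\ne0$ and $df_1-df_2$ is not parallel to $df$. The last term therefore contributes at most $-c\rho''/\delta$ to (2.2), and the other terms are bounded.

Consider points outside $O'$. There is $a_0>0$, independent of small $\delta$, such that the other terms have a negative sum when $a\le a_0$ or $a\ge1-a_0$. Indeed, the sum is then close to $\theta[f_2]$ or to $\theta[f_1]$. For $a_0\le a\le1-a_0$, the function $\rho''$ is bounded below, and the last term dominates when $\delta$ is small. ∎

**Lemma 5.2.** *Let $A$ be a non-empty compact subset of a slice. Suppose that near each $q\in\partial A$ there is a smooth function $f$ with*

$$f(q)=0,\qquad df(q)\ne0,\qquad \{f\le0\}\subset A,\qquad \theta[f](q)<0.$$

*Then $A$ lies in the interior of a compact domain with outer trapped boundary.*

*Proof.* Add a small positive multiple of $\operatorname{dist}(\cdot,q)^2$ to $f$. On a small closed ball $B$ about $q$ we then have $\theta[f]<0$ and $\{f\le0\}\setminus\{q\}\subset\operatorname{int}A$.

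Let $f'\ge0$ be smooth, vanish on the concentric half-ball, and be large near $\partial B$. For a small regular value $c>0$, the set $D_q=\{f+f'\le c\}\subset B$ is a smooth domain with $q$ in its interior. The part of $\partial D_q$ outside the open half-ball lies in $\operatorname{int}A$. Hence $\theta<0$ on $\partial D_q\setminus\operatorname{int}A$.

Finitely many of the interiors of the $D_q$ cover $\partial A$. Together with the interior of one smooth domain $D_0\subset\operatorname{int}A$, they cover $A$. Choose an open set $O\supset A$ whose closure they also cover.

Now join the domains one at a time by Lemma 5.1. At each step, first enlarge the next domain slightly to achieve transversality, using Sard's theorem. Also enlarge $O$ slightly, keeping its closure inside the union of the original interiors. The final domain contains the final $O$ in its interior, so $\theta<0$ on its whole boundary. ∎

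### 5.2 Reconvergence of generators

Let $K\subset\mathcal M$ be compact. Every point of $\partial J^+(K)\setminus K$ lies on a *generator*, that is, a null geodesic in $\partial J^+(K)$ that starts on $K$. We say that a generator *reconverges* at one of its points if it is orthogonal there to a piece of smooth spacelike surface $S\subset J^+(K)$ whose expansion in its direction is negative.

**Proposition 5.3.** *Let $\Sigma'$ be a slice with $K\subset I^-(\Sigma')$, where $K$ is non-empty. Suppose that every generator that reaches $\Sigma'$ reconverges strictly before $\Sigma'$. Then $J^+(K)\cap\Sigma'$ lies in the interior of a compact domain with outer trapped boundary.*

*Proof.* The set $A=J^+(K)\cap\Sigma'$ is compact. A point $q\in\partial A$ lies on a generator $\gamma$. Let $S$ be the surface at which $\gamma$ reconverges, and let $q_0=S\cap\gamma$. There is no focal point of $S$ strictly between $q_0$ and $q$, since otherwise $q\in I^+(K)$.

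Displace $S$ along its other future null normal by a small multiple of $\operatorname{dist}(\cdot,q_0)^2$. The new surface $S'$ lies in $J^+(K)$ and is tangent to $S$ at $q_0$. Its null second fundamental form exceeds that of $S$ by a small positive multiple of the metric, so its expansion is still negative.

The index form of $S$ on the segment from $q_0$ to $q$ is positive semidefinite. Its null vectors are $S$-Jacobi fields, and a non-zero such field does not vanish at $q_0$. Hence the index form of $S'$ is positive definite, and $S'$ has no focal point up to and including $q$.

Near $q$, the null geodesics from $S'$ therefore form a smooth null hypersurface in $J^+(K)$. By Raychaudhuri's equation, its expansion at $q$ is negative. Its future side lies in $J^+(K)$. Its intersection with $\Sigma'$ thus provides the function $f$ required in Lemma 5.2. ∎

## 6 The formation of trapped surfaces

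In this section we prove Theorem 1.3.

### 6.1 A surface ahead of the two fronts

By (1.2) and (1.5), we can choose $U_0$, $r_0$ and smooth functions $\omega_i\ge0$, supported in $\{|X|<r_0\}$, such that

$$\omega_i<e_{i,U_0}\ \text{ on }\operatorname{supp}\omega_i,\qquad 64\,\frac{\int\omega_1\int\omega_2}{\mathcal E_1\mathcal E_2}\,|\nabla G_1|\,|\nabla G_2|>4\ \text{ on }\partial\mathcal D. \tag{6.1}$$

Here $e_{i,U_0}$ is the function of Section 3.3 for the $i$-th pulse. For a small $\eta>0$, let $\Psi_i$ solve

$$-\tfrac12\Delta\Psi_i=\lambda\varepsilon^2\omega_i(x-x_i)-\frac\eta\mu\quad\text{in }\mu\mathcal D,\qquad \Psi_i=0\quad\text{on }\mu\,\partial\mathcal D. \tag{6.2}$$

Put $\psi_i(X)=\Psi_i(x_i+X)/(\lambda\varepsilon^2)$.

**Lemma 6.1.** *If $\eta$ is small and $\mu$ is large, then:*

1. *$0<\psi_i\le C\log\mu$ in the interior of its domain;*
2. *$|\nabla\Psi_1|\,|\nabla\Psi_2|>4$ on $\mu\,\partial\mathcal D$;*
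3. *$\psi_i\ge1$ and $|\nabla\psi_i|+|\nabla^2\psi_i|\le C$ for $|X|\le r_0+1$.*

*Proof.* Let $w$ solve $-\Delta w=1$ in $\mathcal D$, with zero boundary values. By (1.3), for $\xi\in\mathcal D$,

$$\frac{\Psi_i(\mu\xi)}{\mu}=\frac8{\sqrt{\mathcal E_1\mathcal E_2}}\int G\Big(\xi,\,y_i+\frac X\mu\Big)\,\omega_i(X)\,dX-2\eta\,w(\xi).$$

By Hopf's lemma, $G(\cdot,y')\ge cw$ for $y'$ near $y_i$. This gives positivity for small $\eta$.

As $\mu\to\infty$, the integral converges to $(\int\omega_i)\,G_i$ in $C^1$ near $\partial\mathcal D$. Together with (6.1), this gives item 2.

The remaining bounds follow by writing $G$ as $-\log|\xi-y'|$ plus a function that is smooth for $y'$ near $y_i$. In particular, $\psi_i=\pi^{-1}(\int\omega_i)\log\mu+O(1)$ for $|X|\le r_0+1$. ∎

Fix $\eta$, and then fix $\mu_0$ so that Lemma 6.1 holds for $\mu\ge\mu_0$. Define

$$K=K_1\cup K_2,\qquad K_1=\{u=0,\ v=-\Psi_1(x)\},\qquad K_2=\{v=0,\ u=-\Psi_2(x)\},$$

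where $x$ ranges over $\mu\overline{\mathcal D}$. The two pieces meet along the rim $\{u=v=0,\ x\in\mu\,\partial\mathcal D\}$.

By (1.4), we have $\psi_i\le C\varepsilon^{-1/4}\le\varepsilon^{-1}$. Thus $\Psi_i\le\lambda\varepsilon$, and $K$ lies in the interior of the flat region (4.1). In the $i$-th rest frame,

$$K_i=\{U=0,\ V=4-\varepsilon^2\psi_i(X)\}.$$

So Proposition 3.2 applies to the part of $K_i$ above $\operatorname{supp}\omega_i$. By Section 4, the geodesic segments it describes lie in the development $\mathcal M$ of $\Sigma$ when $R$ is large.

### 6.2 The generators

Let $Q\subset\mathcal M$ be the compact set consisting of $K$, these geodesic segments, and the region $\{u=v=0,\ x\in\mu\overline{\mathcal D}\}$. Let $\Sigma'$ be any slice with $Q\subset I^-(\Sigma')$. Such slices exist by [6].

Consider a generator of $\partial J^+(K)$, with initial tangent $N$. If $Y$ is the initial velocity of a curve in $K$ issuing from the same point, then

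$$g(N,Y)\le0. \tag{6.3}$$

Otherwise, moving the initial point along that curve would put the generator in $I^+(K)$. There are four cases.

**Case 1: the generator starts on the rim.** Let $\nu$ be the outward unit normal of $\mu\mathcal D$. Apply (6.3) with $Y=-\nu-|\nabla\Psi_1|\partial_v$ and with $Y=-\nu-|\nabla\Psi_2|\partial_u$. This gives

$$N^x\cdot\nu\ge\tfrac12|\nabla\Psi_1|\,N^u\ge0,\qquad N^x\cdot\nu\ge\tfrac12|\nabla\Psi_2|\,N^v\ge0.$$

Since $N$ is null, $N^uN^v=|N^x|^2$. Multiplying the two inequalities and using item 2 of Lemma 6.1, we get $N^x=0$. The inequalities then give $N^u=N^v=0$. So no generator starts on the rim.

In the other cases the generator starts at an interior point of one piece, say $K_1$, with transverse position $x$. By (6.3) it is normal to $K_1$. Its direction is therefore $\partial_v$ or the vector $L$ of (2.4).

**Case 2: the direction is $\partial_v$.** The geodesic reaches the point $(u,v)=(0,0)$ above $x$. This point is also reached from $K_2$, in the direction $\partial_u$. Every later point of the geodesic is joined to $K_2$ by a broken null curve, and so lies in $I^+(K)$. Thus the geodesic leaves $\partial J^+(K)$ before it reaches $\Sigma'$.

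**Case 3: the direction is $L$, and $x-x_1\notin\operatorname{supp}\omega_1$.** By (2.4) and (6.2), the expansion of $K_1$ is $-\eta/\mu<0$. The generator reconverges at its initial point.

**Case 4: the direction is $L$, and $X=x-x_1\in\operatorname{supp}\omega_1$.** By (6.2), we have $-\frac12\Delta\psi_1\le\omega_1$. Proposition 3.2 and (6.1) give, at affine parameter $U_0$,

$$\theta\le\varepsilon^2\big(\omega_1(X)-e_{1,U_0}(X)\big)+C\varepsilon^3\le-c\varepsilon^2+C\varepsilon^3<0.$$

Here $c>0$ because $\operatorname{supp}\omega_1$ is compact. There are no focal points, so the neighbouring geodesics at parameter $U_0$ form a smooth spacelike surface in $J^+(K)$. The generator therefore reconverges at a point of $Q$.

The hypotheses of Proposition 5.3 are satisfied. Hence $J^+(K)\cap\Sigma'$ lies inside a compact domain with outer trapped boundary. The flat region $\{u=v=0,\ x\in\mu\mathcal D\}$ lies in $J^+(K)$. This proves Theorem 1.3. ∎

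By Theorem 1.1, the development is future null geodesically incomplete.

## 7 The impact parameter

It remains to prove Theorem 1.4. Identify $\mathbb R^2$ with $\mathbb C$, and translate and rotate so that $y_1=a$ and $y_2=-a$, where $2a=b/\mu$. Let $\mathcal D$ be the disc of radius $r>a$ about the origin. On its boundary, the Poisson kernel gives

$$|\nabla G_1|\,|\nabla G_2|(\xi)=\frac{(r^2-a^2)^2}{r^2\,|\xi^2-a^2|^2}\ge\frac{(r^2-a^2)^2}{r^2(r^2+a^2)^2}.$$

Thus $\mathcal D$ is admissible whenever

$$r<4\,\frac{1-(a/r)^2}{1+(a/r)^2}.$$

If $a=0$, this holds for every $r<4$. If $2a<12/5$, choose $r$ with $2a<r<12/5$. Then $a/r<1/2$, so the right-hand side exceeds $12/5$. This proves Theorem 1.4. ∎

## References

1. P. C. Aichelburg, R. U. Sexl, *On the gravitational field of a massless particle*, Gen. Rel. Grav. 2 (1971).
2. X. An, *A scale-critical trapped surface formation criterion: a new proof via signature for decay rates*, Ann. PDE 8 (2022).
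3. X. An, N. Athanasiou, *A scale-critical trapped surface formation criterion for the Einstein–Maxwell system*, J. Math. Pures Appl. 167 (2022).
4. X. An, J. Luk, *Trapped surfaces in vacuum arising dynamically from mild incoming radiation*, Adv. Theor. Math. Phys. 21 (2017).
5. L. Andersson, J. Metzger, *The area of horizons and the trapped region*, Comm. Math. Phys. 290 (2009).
6. A. N. Bernal, M. Sánchez, *Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes*, Comm. Math. Phys. 257 (2005).
7. A. Carlotto, R. Schoen, *Localizing solutions of the Einstein constraint equations*, Invent. Math. 205 (2016).
8. N. T. Carruth, *Trapped surface formation via radial boosts*, arXiv:2608.11706.
9. X. Chen, S. Klainerman, *Formation of trapped surfaces from spacelike initial data*, arXiv:2607.11236.
10. M. W. Choptuik, F. Pretorius, *Ultrarelativistic particle collisions*, Phys. Rev. Lett. 104 (2010).
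11. D. Christodoulou, *The Formation of Black Holes in General Relativity*, EMS, 2009.
12. D. Christodoulou, N. O'Murchadha, *The boost problem in general relativity*, Comm. Math. Phys. 80 (1981).
13. D. M. Eardley, S. B. Giddings, *Classical black hole production in high-energy collisions*, Phys. Rev. D 66 (2002).
14. S. B. Giddings, V. S. Rychkov, *Black holes from colliding wavepackets*, Phys. Rev. D 70 (2004).
15. C. Kehle, R. Unger, *Event horizon gluing and black hole formation in vacuum: the very slowly rotating case*, arXiv:2304.08455.
16. S. Klainerman, J. Luk, I. Rodnianski, *A fully anisotropic mechanism for formation of trapped surfaces in vacuum*, Invent. Math. 198 (2014).
17. S. Klainerman, I. Rodnianski, *On the formation of trapped surfaces*, Acta Math. 208 (2012).
18. E. Kohlprath, G. Veneziano, *Black holes from high-energy beam–beam collisions*, JHEP 06 (2002).
19. M. Kriele, S. A. Hayward, *Outer trapped surfaces and their apparent horizon*, J. Math. Phys. 38 (1997).
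20. J. Li, P. Yu, *Construction of Cauchy data of vacuum Einstein field equations evolving to black holes*, Ann. of Math. 181 (2015).
21. Y. Mao, Z. Tao, *Localized initial data for Einstein equations*, arXiv:2210.09437.
22. R. Penrose, *Gravitational collapse and space-time singularities*, Phys. Rev. Lett. 14 (1965).
23. F. Pretorius, W. E. East, *Black hole formation from the collision of plane-fronted gravitational waves*, Phys. Rev. D 98 (2018).
24. D. Shen, J. Wan, *Cauchy data for formation of multiple black holes with prescribed ADM parameters*, arXiv:2601.01517.
25. P. Yu, *Dynamical formation of black holes due to the condensation of matter field*, arXiv:1105.5898.
26. U. Yurtsever, *Singularities in the collisions of almost-plane gravitational waves*, Phys. Rev. D 38 (1988).
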